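# Invariance of white noise for the modified KdV and cubic Schrödinger equations on the circle, focusing and defocusing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global dynamics with white-noise initial data for the renormalized mKdV equation on the circle, real or complex, and for the Wick-ordered cubic NLS. Both signs of the nonlinearity and every variance are allowed. Classical solutions with smoothed data converge in probability in $C_tH^s$, $s<-1/2$, after one additional conserved frequency shift in the case of complex mKdV. The limit is a flow that preserves white noise, and it is the unique solution of an integrated Lax equation. The proof does not use self-adjointness of the Lax operator.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, and let $\sigma=1$ (defocusing) or $\sigma=-1$ (focusing). Write $\mathsf M=\int|u|^2$ and $\mathsf P=\operatorname{Im}\int\bar uu_x$. We study

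$$u_t+u_{xxx}=6\sigma\big((|u|^2-\mathsf M)u_x-i\mathsf Pu\big),\tag{1.1}$$

$$iu_t+u_{xx}=2\sigma(|u|^2-2\mathsf M)u.\tag{1.2}$$

For smooth solutions, the terms containing $\mathsf M$ and $\mathsf P$ amount to a translation and a phase rotation at constant speeds. Equation (1.1) is Chapouto's renormalization of mKdV [C]. For real $u$ one has $\mathsf P=0$, and it is the usual renormalized mKdV. We treat three cases:

- **(R)** equation (1.1) with $u$ real;
- **(C)** equation (1.1) with $u$ complex;
- **(S)** equation (1.2).

Fix $q>0$. Let $\xi$ be white noise on $\mathbb T$ with $\mathbb E|\hat\xi(n)|^2=q$, real in case (R) and complex otherwise. Let $\mu$ be its law.

### Previous results

Each conservation law $\int|\partial^ju|^2+\cdots$ should give an invariant measure. For $j=1$ this was proved by Bourgain [B] for NLS and real mKdV, and by Lee, Pavlović, Staffilani and Visciglia [LPSV] for complex mKdV. Higher conservation laws are treated in [Z, KNPSV]. Chapouto and Forlano [CF] obtained invariant measures on $H^s$, $0<s<1/2$, for defocusing real mKdV and defocusing NLS.

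The case $j=0$ is white noise. It lies below the scaling-critical space $H^{-1/2}$. It also lies outside the spaces $\mathcal FL^p$, $p<\infty$, in which Kappeler and Molnar [KM] proved local well-posedness of the real defocusing equation (1.1). White noise is invariant for KdV, where it is subcritical [QV, O, KMV]. Oh, Quastel and Valkó [OQV] showed that it is a weak limit of invariant measures for mKdV and cubic NLS, and raised the problem of defining the flows on its support.

Deya's recent preprint [D] solves this problem for the *defocusing NLS*. It proves convergence of the Galerkin approximations, using coordinates attached to the gaps of the self-adjoint Lax operator, and makes no uniqueness statement. To our knowledge the problem was open for mKdV in all four cases (real or complex, either sign) and for the focusing NLS.

### The result

Let $\mathsf m(s)=\sum_{j=0}^\ell c_js^{2j}$ be a polynomial that is positive on $\mathbb R$, with $c_0=1$, $c_\ell>0$ and $\ell\ge5$. Define $\xi_N$ by
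$$\hat\xi_N(n)=\mathsf m(2\pi n/N)^{-1/2}\,\hat\xi(n).$$
An example is $\xi_N=(1-N^{-2}\partial_x^2)^{-3}\xi$. Let $u_N$ be the global classical solution of (1.1) or (1.2) with data $\xi_N$.

**Theorem 1.1.** *Let $\sigma=\pm1$ and $q>0$. In each of the cases (R), (C), (S) there are measurable maps $\Phi_t$, $t\in\mathbb R$, defined $\mu$-almost everywhere and independent of $\mathsf m$, with the following properties.*

1. *(Convergence.) The process $u(t)=\Phi_t\xi$ has a continuous version. For all $T<\infty$ and $s<-1/2$,*
$$\sup_{|t|\le T}\|e^{i\nu_Nt}u_N(t)-u(t)\|_{H^s}\to0\quad\text{in probability}.$$
*In cases (R) and (S), $\nu_N=0$. In case (C), $\nu_N$ is the value at $\xi_N$ of a real conserved quantity defined in Section 6.*
2. *(Invariance.) Each $\Phi_t$ preserves $\mu$, and $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ almost everywhere.*
3. *(Uniqueness.) There is a set $\mathcal X$ of full measure such that, for each $t$ and almost every $v$, $\Phi_tv$ is the only element of $\mathcal X$ related to $v$ by the integrated Lax equation of Definition 7.1.*

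In particular the renormalized nonlinearities converge as space-time distributions, and $u$ solves the equation in this limiting sense. We do not express this limit through truncations of $u$ itself, as [D] does for defocusing NLS. We do not treat sharp Fourier cutoffs of the data, and we do not decide whether $\nu_N$ can be omitted in case (C).

### Method

The law of $u_N(t)$ is close to that of $\xi_N$ in total variation (Section 2). Hence, at any given time, the monodromy matrix of the Lax operator is nearly diagonal outside a thin strip around the real axis (Section 3). The monodromy matrices at two times are conjugate by an entire matrix function $U$.

The main step is a bound on $U$ that is uniform in $N$ (Section 4). It comes from Green's identity on the spectral curve, and needs no information on the position of the spectrum inside the strip. This is why the sign $\sigma$ does not matter. A quantitative Liouville theorem (Section 5) then gives both uniqueness and equicontinuity in time.

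Several ideas come from elsewhere. The interpolating measures follow [OQV], and their treatment by almost conservation follows [Z, TV, KNPSV]. The use of the spectral curve is modelled on Baker–Akhiezer theory [Kr]. Series for the white-noise transfer matrix, a harmonic problem for the frequencies and a Liouville principle also appear, in the self-adjoint setting, in [D]. The passage from uniqueness to convergence in probability is that of [GK].

Constants may depend on $q$ and $\mathsf m$, but not on $N$ or on the parameter $K$ below unless we say so. We write $\mu_N$ for the law of $\xi_N$, $\mu_\infty=\mu$, and $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm.

## 2. Smoothed white noise is asymptotically invariant

We use two classical facts.

First, both equations conserve $E_j=\|\partial^ju\|_{L^2}^2+R_j$ for $j\ge0$ [FT]. Here $R_0=0$, and $R_j$ is a real, phase-invariant, finite sum of integrals of monomials in $u,\bar u$ and their derivatives. A monomial has $f\ge4$ factors and $2j+2-f$ derivatives. After integration by parts, each factor carries at most $j-1$ derivatives.

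Second, the energy method and these conservation laws give a global flow $S_t$ on $H^{\ell-3/4}$. The Galerkin solutions with data $\Pi_Lu$ converge to $S_tu$ in $H^{\ell-1}$, locally uniformly in $t$. Here $\Pi_L$ projects to $|n|\le L$. The Galerkin flows $S_t^L$ are Hamiltonian and preserve Lebesgue measure.

**Proposition 2.1.** *There are events $\mathcal A_N$ with $\mathbb P(\mathcal A_N)\to1$ and functions $F_N$ with $\|F_N-1\|_{L^2(\mu_N)}\to0$ such that, for $|t|\le N$ and all Borel sets $B$,*
$$\mathbb P(\mathcal A_N,\ u_N(t)\in B)\le\int_BF_N\,d\mu_N.\tag{2.1}$$
*In the complex cases, $\mathcal A_N$ is invariant under constant phase rotations of $\xi$.*

Thus the law of $u_N(t)$ is within $o(1)$ of $\mu_N$ in total variation. For large $N$, the left side of (2.1) is at most $2\mu_N(B)^{1/2}$.

*Proof.* Let $\beta=1/q$ in the complex cases and $\beta=1/(2q)$ in case (R). Put
$$\mathsf H=\beta\sum_j c_jN^{-2j}E_j,\qquad R=\beta\sum_j c_jN^{-2j}R_j,\qquad\varpi=e^{-R}\mu_N.$$
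The quadratic part of $\mathsf H$ is the exponent of the Gaussian measure $\mu_N$. The measure $\varpi$ is finite on bounded subsets of $H^{\ell-1}$.

*Step 1: $\varpi(S_t^{-1}B)\le\varpi(B)$.* In this step $N$ is fixed. Along the Galerkin flow,
$$\dot{\mathsf H}=-dR(u)[(1-\Pi_L)\mathcal N(u)],$$
where $\mathcal N$ is a multiple of $|u|^2u_x$ or $|u|^2u$. Let $s=\ell-1/4$. We bound both factors up to powers of $1+\sup_n\langle n\rangle^s|\hat u(n)|$, a quantity with all moments finite.

In $(1-\Pi_L)\mathcal N(u)$, the largest input frequency $n_1$ exceeds $L/3$ in modulus. Given the other two, it takes at most $|n_2|+|n_3|$ values. So the Fourier coefficients of this function have $\ell^1$ norm $O(L^{1-s})$. Putting all derivatives on the highest frequency gives $|dR(u)[ce^{2\pi inx}]|=O(|c|L^{2\ell-2-s})$, uniformly in $n$. Hence $\dot{\mathsf H}=O(L^{-1/2})$ in $L^1((\Pi_L)_*\mu_N)$.

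Let $\varpi_L=e^{-R}(\Pi_L)_*\mu_N$. Suppose the Galerkin trajectories from a set $A$ stay in a fixed ball of $H^{\ell-1}$ up to time $t$. Liouville's theorem gives $|\varpi_L(S_t^LA)-\varpi_L(A)|\le CL^{-1/2}$, uniformly in $A$. Let $L\to\infty$, apply Fatou's lemma, and then let the ball grow. We obtain $\varpi(S_t^{-1}O)\le\varpi(\overline O)$ for bounded open $O\subset H^{\ell-1}$. Shrinking $O$ to a compact set and using inner regularity proves the claim.

*Step 2: the density is nearly constant.* Write $u(x)=N\tilde u(Nx)$, with $\tilde u$ on the circle of length $N$. Then $R(u)=\beta N\sum_j c_jR_j(\tilde u)$. The Gagliardo–Nirenberg inequalities give, uniformly in $N$,
$$|R_j(\tilde u)|\le C\|\tilde u\|_{L^\infty}^2(1+\|\tilde u\|_{L^\infty})^{2j-2}\|\tilde u\|_{H^{j-1}}^2.\tag{2.2}$$
By induction on $j$, the bound $\|\tilde u(0)\|_{H^{\ell-1}}\le C_1$ implies $\|\tilde u(t)\|_{H^{\ell-1}}\le C_2$ for all $t$. It then also implies $\|u_t\|_{L^\infty}\le CN^4$.

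Under $\mu_N$, the field $N^{1/2}\tilde u$ and its first $\ell-1$ derivatives have covariances bounded by $Ce^{-c\operatorname{dist}(x,x')}$. So for large $C_1$ we have $\|\tilde u\|_{H^{\ell-1}}\le C_1$ with probability tending to one. Wick's formula gives $\operatorname{Var}R=O(1/N)$. By hypercontractivity, for some $c>0$,
$$\mu_N(|R-\mathbb ER|>N^{-1/4})\le Ce^{-N^{c}}.$$

Fix $0<\delta<\min(c/2,1/2)$ and set
$$\mathcal B=\{\|\tilde u\|_{H^{\ell-1}}\le C_2,\ \|u\|_{L^\infty}\le2N^{1/2+\delta}\},\qquad F_N=\mathbf 1_{\mathcal B}\exp(N^{-1/4}-R+\mathbb ER).$$
By (2.2), $|R-\mathbb ER|\le CN^{2\delta}$ on $\mathcal B$. Hence $F_N\to1$ in $L^2(\mu_N)$.

Let $\mathcal A_N^0$ be the event that the data satisfy $\|\tilde u\|_{H^{\ell-1}}\le C_1$ and $|R-\mathbb ER|\le N^{-1/4}$. Step 1 gives (2.1) with $\mathcal A_N^0$ in place of $\mathcal A_N$, for all $B\subset\mathcal B$.

Apply this to $B=\mathcal B\cap\{\|u\|_{L^\infty}\ge N^{1/2+\delta}\}$, which has measure $O(N^{-\infty})$, at all times in $N^{-4}\mathbb Z\cap[-N,N]$. Between consecutive such times, $\|u\|_{L^\infty}$ changes by $O(1)$. Therefore the event
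$$\mathcal A_N=\mathcal A_N^0\cap\{u_N(t)\in\mathcal B\text{ for all }|t|\le N\}$$
has probability tending to one, and (2.1) holds. ∎

## 3. Transfer matrices

Write $\lambda=\alpha+i\eta$ and
$$J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad Q=\begin{pmatrix}0&u\\\sigma\bar u&0\end{pmatrix},\quad A=-i\lambda J+Q,\quad\mathsf C=\begin{pmatrix}0&1\\\sigma&0\end{pmatrix}.$$
We denote the matrix units by $e_{ij}$. For an interval $I$ of length at most one, $Y_I(\lambda)=Y_I(\lambda;u)$ is the transfer matrix of $\psi_x=A\psi$ across $I$. The monodromy matrix is $M_x=Y_{[x,x+1]}$.

An entire function $Y:\mathbb C\to SL_2(\mathbb C)$ is *symmetric* if $\overline{Y(\bar\lambda)}=\mathsf CY(\lambda)\mathsf C^{-1}$. On the real axis it then takes values in $SU(1,1)$ if $\sigma=1$, and in $SU(2)$ if $\sigma=-1$. Transfer matrices are symmetric.

### 3.1. Moment bounds

The covariance $\mathcal C_N(x-x')=\mathbb E\,\xi_N(x)\overline{\xi_N(x')}$ is even and bounded in $L^1(\mathbb T)$. Define
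$$\gamma_I(\lambda)=\sigma\iint_{s<s',\ s,s'\in I}\mathcal C_N(s'-s)e^{2i\lambda(s'-s)}\,ds\,ds'.$$
This is uniformly bounded for $\eta\ge-1$. As $N\to\infty$ it tends locally uniformly to $\sigma q|I|/2$, which we take as its value for $N=\infty$. Put $\gamma=\gamma_{[0,1]}$.

**Lemma 3.1.** *Let $\rho$ run through real even approximate identities that are bounded in $L^1$ and make $\rho*\xi$ continuous. Then $Y_I(\cdot\,;\rho*\xi)$ converges in every $L^p(\mathbb P)$, locally uniformly in $\lambda$. The limit $Y_I(\cdot\,;\xi)$ does not depend on the approximation. Under $\mu_N$, for $N\le\infty$, $p<\infty$ and $\eta\ge-1$,*
$$\big\|e^{i\lambda|I|}Y_I-\operatorname{diag}(e^{\gamma_I},e^{2i\lambda|I|})\big\|_p\le C_p(2+\eta)^{-1/2},\tag{3.1}$$
$$\big\|e^{i\lambda|I|}Y_I-\operatorname{diag}(1,e^{2i\lambda|I|})\big\|_p\le C_p|I|^{1/2},\qquad\Big\|Y_I(0)_{12}-\int_Iu\Big\|_p\le C_p|I|^{3/2}.\tag{3.2}$$

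*Proof.* Let $I=[x,x']$ and $E(s)=\operatorname{diag}(1,e^{2i\lambda s})$. Then $e^{i\lambda|I|}Y_I=\sum_n\mathcal I_n$, where
$$\mathcal I_n=\int_{x<x_1<\dots<x_n<x'}E(x'-x_n)Q(x_n)E(x_n-x_{n-1})\cdots Q(x_1)E(x_1-x).$$
Each nonzero entry is one iterated integral with a bounded kernel.

Expand its second moment by Wick's formula and take absolute values. A pairing can be labelled as an ordered list of $n$ ordered pairs in $2^nn!$ ways. Given $2n$ points, there are $\binom{2n}{n}$ ways to distribute them between the two simplices. Hence
$$\|\mathcal I_n\|_2^2\le\frac{C}{2^nn!}\binom{2n}{n}\Big(\iint_{I^2}|\mathcal C_N|\Big)^n\le\frac{(C|I|)^n}{n!}\qquad(n\ge1).\tag{3.3}$$
Hypercontractivity costs a factor $p^{n/2}$, so the series converges in every $L^p$. This gives (3.2), and (3.1) for $\eta\le1$.

Let $\eta\ge1$. For $n\ge1$, the kernel of every entry other than the $(1,1)$ entry contains a factor of modulus $e^{-2\eta(x_1-x)}$ or $e^{-2\eta(x'-x_n)}$. Integrating it improves (3.3) to $C^n/(n!\,\eta)$.

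The $(1,1)$ entry has $n=2m$ and kernel $\prod_je^{2i\lambda(x_{2j}-x_{2j-1})}$. Let $l_m$ be the contribution to its mean of the pairing $\{x_{2j-1},x_{2j}\}$, $1\le j\le m$. Every other pairing, in the first or second moment, contains a factor $e^{-2\eta|s-s'|}$ with $s,s'$ in different pairs. Integrating that factor gains $C/\eta$, and there are at most $(2n)^2$ choices of $s,s'$. So
$$\|(\mathcal I_n)_{11}-l_m\|_2^2\le C^n/(n!\,\eta).$$
The number $l_m$ differs from $\gamma_I^m/m!$ only by configurations in which two of the $m$ intervals overlap. These contain a factor of the same kind, so $|l_m-\gamma_I^m/m!|\le C^m/(m!\,\eta)$. Hypercontractivity and summation give (3.1).

For convergence, consider the mixed second moment of an entry of $\mathcal I_n$ for two kernels $\rho,\rho'$. In each Wick term, write the paired variables as $(s_j,s_j+\delta_j)$. After integration in the $s_j$, the integrand is bounded and has a limit as $\delta\to0$ in each orthant. The nonzero covariances are even approximate identities of mass $q$, so each orthant receives limiting mass $(q/2)^n$. The mixed moment therefore has a limit independent of the kernels, and $\mathcal I_n$ is Cauchy in $L^2$. The bound (3.3) and Cauchy's formula finish the proof. ∎

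For white noise we define $Y_I(\cdot\,;u)$, for all $I$ with dyadic endpoints, as the almost sure limit along a fixed subsequence of Fejér kernels $\rho_L$.

**Lemma 3.2.** *Suppose $v_N\to v$ in probability in $H^{-1}$, and the law of $v_N$ is within $o(1)$ of $\mu_N$ in total variation. Then $v$ has law $\mu$, and $Y_I(\cdot\,;v_N)\to Y_I(\cdot\,;v)$ locally uniformly in probability.*

*Proof.* The first claim is clear. For fixed $L$, the map $u\mapsto Y_I(\cdot\,;\rho_L*u)$ is continuous on $H^{-1}$. By Lemma 3.1, $Y_I(\cdot\,;\rho_L*v_N)-Y_I(\cdot\,;v_N)$ tends to zero in probability as $L,N\to\infty$. The same holds with $v$ in place of $v_N$. ∎

### 3.2. Good matrices and their spectral curves

Fix $\epsilon=10^{-4}$. From now on $K$ is a sufficiently large power of $2$. Put
$$w(\lambda)=(K^2+|\lambda|^2)^{1/2},\qquad h(\alpha)=w(\alpha)^\epsilon,\qquad\Omega_K=\{\eta>h(\alpha)\}.$$
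A symmetric $M$ is *$K$-good* if $\mathcal E(\lambda)=e^{i\lambda}M(\lambda)-e^{\gamma(\lambda)}e_{11}$ satisfies
$$\|\mathcal E(\lambda)\|\le w(\lambda)^{\epsilon/4}(1+\eta)^{-1/2}\qquad(\eta\ge0).$$
Matrices that we compare will always have the same $\gamma$. By (3.1), the mean value inequality on unit discs and a union bound, $M_x$ is $K$-good outside a set of $\mu_N$-measure $O(K^{-\infty})$.

Let $M$ be $K$-good. Then $\|M\|\le Cw^{\epsilon/4}e^{|\eta|}$ everywhere. On $\Omega_K$ we have $\mathcal E=O(K^{-\epsilon/4})$, so
$$M=\Psi e^{-ikJ}\Psi^{-1},\qquad k=\lambda+i\gamma+O(K^{-\epsilon/4}),\qquad\|\Psi-I\|\le Cw^{\epsilon/4}\eta^{-1/2}.\tag{3.4}$$
Here $k$ and $\Psi$ are holomorphic, $\det\Psi=1$ and $\Psi_{11}=\Psi_{22}$.

Let $\Sigma$ be the normalization of the curve $z+z^{-1}=\operatorname{tr}M(\lambda)$. It is a possibly disconnected Riemann surface that covers $\mathbb C$ twice. The eigenline of $M$ with eigenvalue $z$ extends holomorphically to $\Sigma$. We write $\psi_z$ for a local nonvanishing holomorphic section of it.

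The function $y=\log|z|$ is harmonic on $\Sigma$, and $|y|\le|\eta|+C\log w$. We identify $\Omega_K$ with its lift $z=e^{-ik}$, on which $y=\operatorname{Im}k$. A function on $\Sigma$ is called *odd* if it changes sign under $(\lambda,z)\mapsto(\lambda,1/z)$ and is invariant under $(\lambda,z)\mapsto(\bar\lambda,\bar z)$. For example, $y$ is odd.

For vectors and matrices, $|\cdot|_\infty$ denotes the largest modulus of an entry. Put $v_\phi=(e^{i\phi},1)^T$ and $f_\phi=\det(Mv_\phi,v_\phi)$. At a zero $\lambda_j$ of $f_\phi$, the vector $v_\phi$ is an eigenvector, with some eigenvalue $z_j$. Define a measure on $\Sigma$ by
$$\mathcal L_M=\int_0^{2\pi}\sum_{j:\,z_j\ne\pm1}\delta_{(\lambda_j,z_j)}\,\frac{d\phi}{2\pi},$$
counting multiplicities. Jensen's formula gives $\log|\psi|_\infty=\int\log|\det(\psi,v_\phi)|\,d\phi/2\pi$. Hence
$$\Delta\log|\psi_z|_\infty=2\pi\mathcal L_M.\tag{3.5}$$
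The left side has no atoms at the points $z=\pm1$, because $\log|\psi_z|_\infty$ is locally bounded.

On $\Omega_K$ and its conjugate we have $|f_\phi|\asymp e^{|\eta|}$. Applying Jensen's formula at $\alpha_1+2ih(\alpha_1)$ gives
$$\operatorname{supp}\mathcal L_M\subset\{|\eta|\le h\},\qquad\mathcal L_M\{|\alpha-\alpha_1|\le h(\alpha_1)\}\le Ch(\alpha_1).\tag{3.6}$$

### 3.3. A law of large numbers

This subsection is needed only to control the overall phase in cases (C) and (S). For $n\in\pi\mathbb Z$, put
$$X_n(M)=\int(1-|\alpha-n|/\pi)_+\,y\,d\mathcal L_M.$$

**Lemma 3.3.** *In cases (C) and (S), for $N<\infty$, there are constants $x^\pm_{N,L}$ such that*
$$\Big|\sum_{0\le\pm n\le L}X_n(M_0)-x^\pm_{N,L}\Big|\le L(\log L)^{-4}\tag{3.7}$$
*outside a set of $\mu_N$-measure $O(L^{-\infty})$, uniformly in $N$.*

*Proof.* Call an event *typical* if its complement has probability $O(L^{-\infty})$. Define
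$$\|F\|_{(n)}=\sup_{\eta\ge0}(1+\eta)^{1/2}\langle\lambda-n\rangle^{-1/4}\|F(\lambda)\|,\qquad T_n=1+\|\mathcal E\|_{(n)}.$$
By (3.1), $\|T_n\|_p\le C_p$.

Suppose $\Lambda\ge CT_n^4$. The zeros of $f_\phi$ with $|\alpha-n|\le\pi$ then satisfy $|\eta|\le\Lambda$. Moreover $|f_\phi(n+i\Lambda)|\ge1$, and $\|M\|\le e^{C\Lambda}$ for $|\lambda-n|\le30\Lambda$. So $f_\phi$ has $O(\Lambda)$ zeros in $|\lambda-n|\le12\Lambda$. In particular $|X_n|\le CT_n^8$.

*Locality.* Let $\mathcal F_n$ be generated by the modes $\hat\xi(j)$ with $|\pi j+n|\le L^{1/2}$. Resample all other modes independently, and mark the resulting objects with a prime. The derivative of $\mathcal E(\lambda)$ with respect to $u(x)$ is $e^{2inx}Z(x)$, where
$$Z(x)=e^{-2inx}e^{i\lambda}Y_{[x,1]}e_{12}Y_{[0,x]}.$$
The cocycle property and (3.2) give $\|Z(x+s)-Z(x)\|_p\le C_p\langle\lambda-n\rangle s^{1/2}$ for $0\le x\le x+s\le1$. We also have
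$$\sum_{|j|>R}\|\hat Z(j)\|^2\le CR\int_0^{1/R}\|Z(\cdot+s)-Z\|_{L^2(\mathbb T)}^2\,ds.$$
The derivative with respect to $\bar u$ is treated in the same way. So the gradient of $\mathcal E(\lambda)$ in the resampled modes has $L^p$ norm at most $C_p\langle\lambda-n\rangle L^{-1/4}$.

The Gaussian Poincaré inequality $\|F-F'\|_p\le C_p\|\nabla F\|_p$ [P], applied in the resampled modes, gives the same bound for $\mathcal E(\lambda)-\mathcal E'(\lambda)$. Interpolating with (3.1),
$$\|\mathcal E(\lambda)-\mathcal E'(\lambda)\|_p\le C_p(2+\eta)^{-1/2}\langle\lambda-n\rangle^{1/8}L^{-1/48}.$$
Hence $\|\mathcal E-\mathcal E'\|_{(n)}\le L^{-1/50}$ is typical.

*Stability.* Put $T_*=(\log L)^{1/20}$. Assume the typical event just obtained, and that $T_n,T_n'\le3T_*$. Take $\Lambda=C(\log L)^{1/5}$ and $s=e^{-\sqrt{\log L}}$. Divide $f_\phi$ by a Blaschke product and apply Harnack's inequality. This gives $|f_\phi|\ge(s/C\Lambda)^{C\Lambda}$ at points of $|\lambda-n|\le3\Lambda$ whose distance from the zeros is at least $s$.

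This lower bound exceeds $|f_\phi-f_\phi'|\le e^{C\Lambda}L^{-1/50}$. By Rouché's theorem, the relevant zeros of $f_\phi$ and $f_\phi'$ can be matched within distance $C\Lambda s$. At a zero, $y=\log|Mv_\phi|_\infty$, and this function of $\lambda$ has Lipschitz constant $e^{C\Lambda}$. Therefore $|X_n-X_n'|\le e^{C\Lambda}s$.

*Averaging.* Let $X_n^*=X_n\min(1,(2-T_n/T_*)_+)$. Then
$$|X_n-X_n^*|\le CT_n^{108}(\log L)^{-5}.$$
Let $V_n$ be either $X_n^*$ or $\min(T_n^{108},L^{1/100})$. In both cases $|V_n|\le CL^{1/100}$, and $|V_n-V_n'|\le(\log L)^{-5}$ is typical. Hence $|V_n-\mathbb E[V_n|\mathcal F_n]|\le2(\log L)^{-5}$ is typical.

These conditional expectations are independent along progressions of spacing greater than $2L^{1/2}$. By Hoeffding's inequality on each progression, typically
$$\sum_{0\le\pm n\le L}(V_n-\mathbb EV_n)=O(L(\log L)^{-5}).$$
The second choice of $V_n$ shows that typically $\sum_{0\le\pm n\le L}T_n^{108}\le CL$. The first choice now gives (3.7). ∎

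### 3.4. Regular potentials

Let $\delta_K$ be the largest power of $2$ not exceeding $K^{-1/20}$. The *grid* is $\delta_K\mathbb Z\cap[0,1]$. Put $\lambda_K=iK^{1/4}$. For a given $N\le\infty$, a potential $u$ with continuous primitive is *$K$-regular* if:

- **(G1)** $M_x$ is $K$-good for every grid point $x$.
- **(G2)** For every grid point $x$, the matrix inside the norm in (3.1), with $I=[0,x]$ and $\lambda=\lambda_K$, has norm at most $K^{-1/10}$.
- **(G3)** On each grid cell $I$, $\|Y_I(0)\|\le2$ and $|Y_I(0)_{12}-\int_Iu|\le\delta_K^{4/3}$. On every interval $I$ of length at most $\delta_K$, $|\int_Iu|\le\delta_K^{1/3}$.
- **(G4)** If $N<\infty$ and we are in case (C) or (S), then (3.7) holds for all integers $L\ge K^{1/10}$.

Lemmas 3.1 and 3.3, together with Kolmogorov's criterion for the primitive of $u$, give
$$\mu_N(u\text{ is not }K\text{-regular})=O(K^{-\infty}),\quad\text{uniformly in }N\le\infty.\tag{3.8}$$

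## 4. The estimate on the spectral curve

Sections 4 and 5 are deterministic. Let $D(k)=4k^3$ for mKdV and $D(k)=2k^2$ for NLS, and let $d$ be the degree of $D$.

Let $M,M'$ be $K$-good. An *intertwiner* from $M$ to $M'$ is a symmetric entire function $U$ of finite order with $UM=M'U$. The two matrices then have the same $\Sigma$ and $k$. On $\Omega_K$,
$$U=\Psi'e^{-i\theta J}\Psi^{-1},\tag{4.1}$$
where $\theta=\theta_U$ is holomorphic and defined modulo $2\pi$. The function
$$g_U=\frac12\log\frac{|U\psi_z|_\infty\,|\psi_{1/z}|_\infty}{|\psi_z|_\infty\,|U\psi_{1/z}|_\infty}$$
is continuous and odd on $\Sigma$. It satisfies $|g_U|\le\log\|U\|+C$, and it equals $\operatorname{Im}\theta$ on $\Omega_K$. Both $\theta_U$ and $g_U$ are additive under composition of intertwiners.

A continuous odd function $g$ on $\Sigma$ has *type* $\tau\in\mathbb R$ if it grows at most polynomially in $\lambda$ and
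$$g-\tau\operatorname{Im}D(k)=O(|\lambda|^{3/2}/\eta)\quad\text{as }\lambda\to\infty\text{ in }\{\eta\ge|\alpha|^{2\epsilon}\}.$$
This condition is qualitative and does not depend on $K$. The next proposition turns it into a uniform bound.

Put $H=h^4$. Let $\chi$ be smooth, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. For $\eta\ge0$ define
$$a=\alpha+\chi(\eta/h)(\operatorname{Re}k-\alpha),$$
and extend $a$ evenly in $\eta$. By (3.4) and Cauchy's estimates, $|a-\alpha|+|\nabla a|+|\nabla^2a|\le C$. Set $\zeta=a+iy$ on $\Sigma$. For $|\eta|\ge3h$, this function is holomorphic or antiholomorphic on each sheet.

For $\lambda_0=\alpha_0+i\eta_0$ with $\eta_0\ge H(\alpha_0)$, put
$$w_0=w(\lambda_0),\qquad k_0=k(\lambda_0),\qquad\Gamma=\log\Big|\frac{\zeta-\bar k_0}{\zeta-k_0}\Big|.$$

**Proposition 4.1.** *Let $g=g_U+G$ have type $\tau$, where $G$ is harmonic on $\Sigma$. The cases $G=0$ and $U=I$ are allowed. For $\eta_0\ge H(\alpha_0)$,*
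$$g(\lambda_0)-\tau\operatorname{Im}D(k_0)=\frac14\int\Gamma\,d(\mathcal L_M-\mathcal L_{M'})+O\Big(\frac{(1+|\tau|w_0^{d-2})w_0^{10\epsilon}}{\eta_0}\Big),\tag{4.2}$$
*and the integral is $O(w_0^\epsilon)$. Moreover,*
$$|g-\tau\operatorname{Im}D(k)|\le C(1+|\tau|)w^{3/2}/\eta\qquad(\eta\ge3h).\tag{4.3}$$
*If $G=0$, then on all of $\mathbb C$*
$$\log\|U\|\le C(|\tau|w^d+w^{10\epsilon}).\tag{4.4}$$
*If $U=I$, then $|G|$ obeys the bound in (4.4) on all of $\Sigma$. The constants do not depend on $M,M',U,G,\tau$ or $K$.*

*Proof.* Put $G_0=\operatorname{Im}D(\zeta)=D'(a)y-\frac16D'''y^3$ and $r=g-\tau G_0$. For $\delta>0$, let
$$W=(1+|\tau|w^{d-2})w^{8\epsilon}+\delta w^{3/2},\qquad X=\sup_{|\eta|=H(\alpha)}|r|/W.$$
The type condition makes $X$ finite. We show that $X\le C$, uniformly in $\delta$.

*Step 1: the maximum principle in the strip $\mathcal S=\{|\eta|\le H(\alpha)\}$.* Fix $\alpha_1$, and put $H_1=H(\alpha_1)$ and $s=|\alpha-\alpha_1|/H_1$. Let $v$ be subharmonic and bounded above by a polynomial. We claim that
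$$v\le B(1+s)^3\text{ on }\partial\mathcal S\quad\Longrightarrow\quad v\le CB\text{ on }\mathcal S\cap\{\alpha=\alpha_1\}.\tag{4.5}$$
Indeed $|H'|\le1/10$, so the harmonic function $b=100+\operatorname{Re}((\lambda-\alpha_1)/H_1)^4$ is at least $5+s^4/2$ on $\mathcal S$. Apply the maximum principle to $v-CBb-\delta'\operatorname{Re}\lambda^{2n}$ with $n$ large, and let $\delta'\to0$.

Define $\omega_M=\log|M-z|_\infty$. Since $M-z^{-1}=-\operatorname{adj}(M-z)$, this is a function of $\lambda$ alone. Taking the trace gives $\omega_M\ge\log|y|$. On $\mathcal S$ we have $\omega_M\le CH$.

The matrix $M-z^{-1}$ is $(z-z^{-1})$ times the spectral projection onto $\psi_z$. It follows that
$$g_U+\tfrac12(\omega_M+\omega_{M'})=\log|U(M-z^{-1})|_\infty,$$
which is subharmonic on $\Sigma$. Add $G-cy$ and take the maximum over the two sheets. For every real $c$, the function
$$v=|g-cy|+\tfrac12(\omega_M+\omega_{M'})$$
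is therefore subharmonic on $\mathbb C$.

Choose $c=\tau D'(\alpha_1)$. On $\mathcal S$,
$$|\tau G_0-cy|\le C|\tau|w(\alpha_1)^{d-2}H_1^2(1+s)^3.$$
So (4.5) applies with $B=C(X+1)W(\alpha_1)$. Since $\alpha_1$ is arbitrary,
$$|r|\le C(X+1)W+\log^+(1/|y|)\quad\text{on }\mathcal S.\tag{4.6}$$

*Step 2: estimates in the narrow strip $\mathcal S_0=\{|\eta|\le3h\}$.* Derivatives and integrals are taken in $\lambda$, on both sheets. If $\Xi(a,y)$ is harmonic in $(a,y)$, then
$$\Delta\Xi=\Xi_a\Delta a+\Xi_{aa}(|\nabla a|^2-|\nabla y|^2)+2\Xi_{ay}\nabla a\cdot\nabla y.\tag{4.7}$$
The right side vanishes outside $\mathcal S_0$.

Near $\mathcal S_0$ we have $|y|\le Ch$. Test the identity $\Delta|y|^{3/2}=\frac34|y|^{-1/2}|\nabla y|^2$ against a cutoff on a box of side comparable to $h$. This gives $\int_{\rm box}|y|^{-1/2}|\nabla y|^2\le Ch^{3/2}$. Consequently
$$|\nabla y|^2\text{ and }|y|^{-1/4}|\nabla y|\text{ have bounded averages on such boxes.}\tag{4.8}$$

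Put $\varrho=|\alpha-\lambda_0|$, so that $\varrho\gg h(\alpha)$. On $\mathcal S_0$ we have $\Gamma=\operatorname{Im}F(\zeta)$, where $F$ is real on the real axis and
$$F'(\zeta)=\frac{2\operatorname{Im}k_0}{(\zeta-k_0)(\zeta-\bar k_0)},\qquad|F^{(j)}|\le C_j\eta_0\varrho^{-1-j}\quad(j\ge1).$$
Hence
$$\Gamma=F'(a)y+O(|y|^3\eta_0\varrho^{-4}),\qquad|\Delta\Gamma|\le C\eta_0\varrho^{-3}\big(|y|(1+|\nabla y|^2)+|\nabla y|\big).\tag{4.9}$$
Since $w(\alpha)\le2w_0\varrho/\eta_0$, we also have
$$\int\frac{\eta_0w^s}{\varrho^3}\,d\alpha\le\frac{Cw_0^s}{\eta_0}\quad(0\le s\le\tfrac74),\qquad\int\frac{\eta_0w^s}{\varrho^2}\,d\alpha\le Cw_0^s\quad(0\le s\le\tfrac12).\tag{4.10}$$

*Step 3: Green's identity.* The function $\Gamma$ is odd. It has four logarithmic poles, lying over $\lambda_0$ and $\bar\lambda_0$. Green's identity on $\Sigma$ and (3.5) give
$$8\pi r(\lambda_0)=2\pi\int\Gamma\,d(\mathcal L_M-\mathcal L_{M'})+\int_{\mathcal S_0}r\,\Delta\Gamma+\tau\lim_{L\to\infty}\int_{\mathcal S_0}\chi_L\Gamma\,\Delta G_0,\tag{4.11}$$
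where $\chi_L=1-\chi(|\lambda|/L)$.

To justify this, use $\chi_L\Gamma$ as the test function. For fixed $\lambda_0$ and $|\lambda|\asymp L$, we have $|\Gamma|\lesssim|y|L^{-2}$ and $|\nabla\Gamma|\lesssim L^{-2}|\nabla y|+L^{-3}|y|$. Outside $\mathcal S$, the terms containing derivatives of $\chi_L$ contribute $O(L^{-1/2}\log L)$, by the type condition. Inside $\mathcal S$ they contribute $O(L^{-1/2+4\epsilon})$, by (4.6) and (4.8).

By (3.6), (4.9) and (4.10), the first integral in (4.11) is $O(w_0^\epsilon)$. By (4.6) and (4.8)–(4.10), the second is at most
$$C(X+1)\int h^2W\eta_0\varrho^{-3}\,d\alpha\le C(X+1)w_0^{2\epsilon}W(\lambda_0)/\eta_0.$$

The third requires a cancellation. By (4.7),
$$\Delta G_0=D''(a)(y\Delta a+2\nabla a\cdot\nabla y)+D'''y(|\nabla a|^2-|\nabla y|^2),$$
and $y(y\Delta a+2\nabla a\cdot\nabla y)=\operatorname{div}(y^2\nabla a)$. Put
$$b=\tfrac13\operatorname{sgn}(\eta)\chi(|\eta|/h)|y|^3,\qquad Z=y^2\nabla a-(\partial_\eta b,-\partial_\alpha b).$$
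Then $\operatorname{div}Z=\operatorname{div}(y^2\nabla a)$. The Cauchy–Riemann equations give $Z=0$ outside $\mathcal S_0$, and $|Z|\le Ch^2$ inside. By (4.9),
$$\Gamma\Delta G_0=F'(a)D''(a)\operatorname{div}Z+O\Big(h^3\eta_0\big(w^{d-2}\varrho^{-3}+D'''\varrho^{-2}\big)(1+|\nabla y|^2)\Big).$$
After integration by parts, the first term obeys the same bound as the error. The term containing $\nabla\chi_L$ is $O(L^{-1+3\epsilon})$. By (4.8) and (4.10), the limit in (4.11) is $O(w_0^{d-2+4\epsilon}/\eta_0)$. Here we used that $D'''=0$ when $d=2$, and that $\eta_0\le w_0$.

Altogether,
$$\Big|r(\lambda_0)-\frac14\int\Gamma\,d(\mathcal L_M-\mathcal L_{M'})\Big|\le C(X+1)\frac{w_0^{2\epsilon}W(\lambda_0)}{\eta_0}.\tag{4.12}$$

*Step 4: conclusion.* Take $\eta_0=H(\alpha_0)\asymp w_0^{4\epsilon}$ in (4.12). Since $r$ is odd, we get $X\le C+CK^{-2\epsilon}(X+1)$. Thus $X\le C$ for large $K$.

Letting $\delta\to0$ in (4.12) proves (4.2). Together with (4.6), this gives (4.3). Outside $\mathcal S$, the bound (4.4) follows from (4.1), (4.2) and symmetry. Inside $\mathcal S$, apply (4.5) to $\log\|U\|$ or to $|G|$. ∎

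**Corollary 4.2.** *Suppose in addition that $\tau=0$, and that $M$ and $M'$ satisfy (3.7), with the same constants $x^\pm_{N,L}$, for all integers $L\ge K^{1/10}$. Then*
$$|g(\lambda_0)|\le C(\log\eta_0)^{-4}\qquad\text{for }\eta_0\ge\max(|\alpha_0|,K^{1/5}).$$

*Proof.* Here $w_0\le C\eta_0^5$. Let $P(\alpha)=2\eta_0/|\alpha-\lambda_0|^2$. By (4.9), $\Gamma=yP(\alpha)(1+O(w_0^{2\epsilon}/\eta_0))$ on $\mathcal S_0$. Replacing $P$ by its piecewise linear interpolant on $\pi\mathbb Z$ has relative error $O(1/\eta_0)$. So (4.2) gives
$$g(\lambda_0)=\frac14\sum_nP(n)\big(X_n(M)-X_n(M')\big)+O(\eta_0^{-1/2}).$$
The partial sums of $X_n(M)-X_n(M')$ up to $\pm L$ are $O(L(\log L)^{-4})$ for $L\ge K^{1/10}$. For smaller $L$ they are $O(K^{1/10+\epsilon})$, by (3.6). Now sum by parts, using $|P'(\alpha)|\le C\eta_0(\eta_0+|\alpha|)^{-3}$. ∎

## 5. Rigidity

**Lemma 5.1.** *Let $U$ be an intertwiner between $K$-good matrices, with $\log\|U\|\le K^{1/100}$ on $|\lambda|\le K$. Put $\phi=\operatorname{Re}\theta_U(\lambda_K)$. Then*
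$$U(\lambda)=e^{-i\phi J}+O(K^{-1/10})\qquad\text{for }|\lambda|\le K^{1/4}.$$

*Proof.* Put $L=K^{1/100}$. We first show that $\|U\|\le C$ on $[-K/8,K/8]$, outside a set of measure $O(L^4)$. If $\sigma=-1$, then $U$ is unitary on the real axis and there is nothing to prove.

Let $\sigma=1$ and $f=U_{11}$. On the real axis, $1\le|f|\le\|U\|\le2|f|$. So $f$ has $O(L)$ zeros $\lambda_j$ in $|\lambda|\le K/2$. Landau's lemma [T, §3.9] gives
$$f'/f=\sum_j(\lambda-\lambda_j)^{-1}+O(L/K)\qquad(|\lambda|\le K/4).$$
Suppose $\alpha\in[-K/8,K/8]$ is at distance at least $L^3$ from these zeros. Then $|f(\alpha\pm iL)|=|f(\alpha)|(1+o(1))$ as $K\to\infty$. By symmetry, both diagonal entries of $U(\alpha+iL)$ have this modulus. By (3.4) and (4.1), its off-diagonal entries are $o(\|U(\alpha+iL)\|)$. Since $\det U=1$, we get $|f(\alpha)|\le2$, as claimed.

Apply the Poisson inequality to $\log\|U\|$ in the two half-discs of radius $K/8$. At points with $|\eta|=K^{1/2}$ and $|\alpha|\le K/16$, it gives $\log\|U\|\le C+CL^5K^{-1/2}\le C$.

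Now consider the rectangle between these two segments. Seen from $|\lambda|\le K^{1/2}$, its short sides have harmonic measure $O(e^{-cK^{1/2}})$. Hence $\|U\|\le C$ on that disc. By Cauchy's estimate, $U(\lambda)=U(0)+O(K^{-1/4})$ for $|\lambda|\le K^{1/4}$.

By (3.4) and (4.1), $U(\lambda_K)=e^{-i\theta(\lambda_K)J}+O(K^{-1/10})$. Finally, $|U_{11}(0)|=|U_{22}(0)|$ forces $\operatorname{Im}\theta(\lambda_K)=O(K^{-1/10})$. ∎

**Proposition 5.2.** *Let $v,v'$ be $K$-regular for the same $N\le\infty$. For each grid point $x$, let $U_x$ be an intertwiner from $M_x(v)$ to $M_x(v')$ such that $g_{U_x}$ has type $\tau$, with $|\tau|\le K^{-3}$. Assume that*
$$Y_{[x,x']}(v')\,U_x=U_{x'}\,Y_{[x,x']}(v)\qquad(x<x').\tag{5.1}$$
*Then, with $\phi=\operatorname{Re}\theta_{U_0}(\lambda_K)$,*
$$\|v'-e^{-2i\phi}v\|_{H^{-1}}\le CK^{-1/60}.$$
*If $U_0(0)$ is a real matrix, then $|e^{-2i\phi}-1|\le CK^{-1/10}$.*

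*Proof.* By (4.4), Lemma 5.1 applies to each $U_x$ and gives a phase $\phi_x$. The last assertion follows at once.

Evaluate (5.1) for the interval $[0,x]$ at $\lambda_K$, multiply by $e^{i\lambda_Kx}$, and compare $(1,1)$ entries using (G2). This gives $e^{-i\phi_x}=e^{-i\phi}+O(K^{-1/10})$.

Next evaluate (5.1) for a grid cell $I$ at $\lambda=0$, and compare $(1,2)$ entries using (G3):
$$\int_I(v'-e^{-2i\phi}v)=O(K^{-1/10}+\delta_K^{4/3}).$$
Sum over the cells, and use the last part of (G3) between grid points. The primitive of $v'-e^{-2i\phi}v$ is then uniformly $O(K^{-1/10}\delta_K^{-1}+\delta_K^{1/3})=O(K^{-1/60})$. ∎

## 6. Classical solutions

### 6.1. The frequency function

The curve of a $K$-good matrix carries at most one harmonic function $G$ of type $1$. Indeed, every multiple of the difference of two such functions has type $0$, and so is bounded by $Cw^{10\epsilon}$ by Proposition 4.1.

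Suppose $G$ exists. In cases (S) and (C), let $\Theta$ be the holomorphic function on $\Omega_K$ with $\operatorname{Im}\Theta=G$, normalized as follows.

In case (S), apply (4.2) with $U=I$ and $d=2$. The gradient estimate for harmonic functions gives $(\Theta-D(k))'(i\kappa)=O(\kappa^{-3/2})$ for $\kappa\ge K$. We choose the real constant in $\Theta$ so that
$$|\Theta(i\kappa)-D(k(i\kappa))|\le C\kappa^{-1/2}\qquad(\kappa\ge K).\tag{6.1}$$

In case (C), we require
$$\operatorname{Re}\Theta(i\kappa)+\int_0^\kappa\big(\chi(y)\,\partial_\alpha G\big)(i\eta)\,d\eta=0\qquad(\kappa\ge K),\tag{6.2}$$
where the integrand is taken on the sheet $y\ge0$. By the Cauchy–Riemann equations, the left side does not depend on $\kappa$.

On the support of $\chi(y)$ we have $|\operatorname{tr}M|\ge2\sinh2$. So for $\eta\le K$ this support stays at distance at least $c(K)>0$ from the branch points. In both cases, the bound on $G$ in Proposition 4.1 therefore gives
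$$|\Theta(i\kappa)|\le C(K)\kappa^3\qquad(\kappa\ge K).\tag{6.3}$$
Neither normalization depends on $K$.

### 6.2. The Lax pair

Let $u=u_N$ with $N<\infty$. This solution is bounded in $H^4\subset C^3$, uniformly in time. Until the end of the proof of Lemma 6.1, constants may depend on the solution and on $N$.

The equation is equivalent to $A_t-V_x+[A,V]=0$. For NLS,
$$V=2\lambda A+iJ(Q_x-Q^2)+2i\sigma\mathsf MJ,$$
and for mKdV,
$$V=4\lambda^2A+2i\lambda J(Q_x-Q^2)-Q_{xx}+2Q^3+[Q_x,Q]-6\sigma\mathsf MA-3i\sigma\mathsf PJ.$$
Define $U_x=U_x(s,t)$ by $\partial_tU_x=V(x,t)U_x$ and $U_x(s,s)=I$. It is symmetric and periodic in $x$, and $\log\|U_x\|\le C|t-s|\langle\lambda\rangle^3$. It satisfies (5.1) with $v=u(s)$ and $v'=u(t)$, so it is an intertwiner from $M_x(u(s))$ to $M_x(u(t))$. In case (R), $U_x(0)$ is real.

Since $u$ is bounded, the series in Lemma 3.1 gives $\mathcal E=O((1+\eta)^{-1})$. So all the matrices $M_x(u(t))$ are $K'$-good for a single $K'$, which depends on the solution.

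**Lemma 6.1.** *The function $g_{U_x(s,t)}$ has type $t-s$. More precisely, for large $\lambda\in\Omega_{K'}$ and a suitable branch of $\theta$,*
$$\theta_{U_x(s,t)}=(t-s)D(k)+O\big((1+|t-s|)/|\lambda|\big).\tag{6.4}$$
*The curve carries a harmonic function $G$ of type $1$, and $G-\operatorname{Im}D(k)=O(1/|\lambda|)$ for large $\lambda\in\Omega_{K'}$.*

*Proof.* The eigenvector $(1,m)^T$ for the eigenvalue $e^{-ik}$ is given by a periodic solution of
$$m_x=2i\lambda m+\sigma\bar u-um^2.$$
For $\eta\ge1$, the inverse of $\partial_x-2i\lambda$ is bounded on $C(\mathbb T)$. Expand $m$ to third order in $1/\lambda$ and apply the contraction principle to the remainder. For large $|\lambda|$ this gives
$$m=\frac{i\sigma\bar u}{2\lambda}+\frac{\sigma\bar u_x}{4\lambda^2}+O(|\lambda|^{-3}),\qquad k=\lambda+i\int um=\lambda-\frac{\sigma\mathsf M}{2\lambda}+\frac{\sigma\mathsf P}{4\lambda^2}+O(|\lambda|^{-3}).$$

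Under $U_x$, the first component of the eigenvector has logarithmic time derivative $V_{11}+V_{12}m$. Substitution gives, up to $O(1/|\lambda|)$,
$$i(V_{11}+V_{12}m)=\begin{cases}2\lambda^2-2\sigma\mathsf M&\text{for NLS},\\4\lambda^3-6\sigma\mathsf M\lambda+3\sigma\mathsf P&\text{for mKdV}.\end{cases}$$
In both cases this equals $D(k)+O(1/|\lambda|)$. This is where the exact form of the renormalization is used. Since $\Psi_{11}=1+O(1/|\lambda|)$, we obtain (6.4).

The functions $T^{-1}g_{U_0(0,T)}$, $T\ge1$, are bounded by $C\langle\lambda\rangle^3$. By (3.5) and (3.6), their Laplacians tend to zero locally as $T\to\infty$. Any weak limit is therefore harmonic, and (6.4) gives its asymptotics. ∎

By uniqueness of $G$, the whole family $T^{-1}g_{U_0(0,T)}$ converges. So $G$ depends measurably on the data. In cases (S) and (C), Lemma 6.1 shows that
$$\nu_N=2\lim_{\kappa\to\infty}\big(D(k(i\kappa))-\Theta(i\kappa)\big)$$
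exists and is real. It depends only on $\operatorname{tr}M_0$. It is therefore conserved, and invariant under constant phase rotations. In case (S) it vanishes by (6.1). In case (R) we set $\nu_N=0$.

**From now on, $u_N$ denotes $e^{i\nu_Nt}u_N$.** Proposition 2.1 remains true for this process, as one sees by averaging over constant phase rotations of $\xi$.

The new intertwiners are $e^{i\nu_NtJ/2}U_x(s,t)e^{-i\nu_NsJ/2}$. They have the same type, and $\theta$ is replaced by $\theta-\nu_N(t-s)/2$. In cases (S) and (C), therefore, $\theta_{U_0}-(t-s)\Theta$ tends to zero along the imaginary axis. Its imaginary part is $g_{U_0}-(t-s)G$, which has type $0$.

Suppose $u_N(s)$ and $u_N(t)$ are $K$-regular. Corollary 4.2 and the gradient estimate bound the derivative of $\theta_{U_0}-(t-s)\Theta$ at $i\kappa$ by $C\kappa^{-1}(\log\kappa)^{-4}$. Integrating from infinity gives
$$|\theta_{U_0(s,t)}(i\kappa)-(t-s)\Theta(i\kappa)|\le C(\log\kappa)^{-3}\qquad(\kappa\ge K^{1/4}).\tag{6.5}$$
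Here $C$ does not depend on $N$, $K$ or the solution.

## 7. Proof of Theorem 1.1

Let $\mathcal X$ be the set of $v\in H^{-1}$, real in case (R), whose transfer matrices over intervals with dyadic endpoints are defined, and which are $K$-regular with $N=\infty$ for all large $K$. By (3.8) and Borel–Cantelli, $\mu(\mathcal X)=1$.

**Definition 7.1.** Let $v,v'\in\mathcal X$. We call $v'$ a *$t$-evolution* of $v$ if there are intertwiners $U_x$ from $M_x(v)$ to $M_x(v')$, for all dyadic $x\in[0,1]$, such that:

- **(E1)** the integrated Lax equation (5.1) holds;
- **(E2)** each $g_{U_x}$ has type $t$;
- **(E3)** in case (R), $U_0(0)$ is real. In cases (S) and (C), the curve of $M_0(v)$ carries a harmonic function of type $1$, and $\theta_{U_0}(i\kappa)-t\Theta(i\kappa)\to0$ modulo $2\pi$ as $\kappa\to\infty$.

This definition does not involve $\mathsf m$.

**Lemma 7.2.** *Each $v\in\mathcal X$ has at most one $t$-evolution.*

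*Proof.* Let $v',v''$ be two, with intertwiners $U_x',U_x''$. The matrices $U_x''(U_x')^{-1}$ satisfy (5.1) for the pair $(v',v'')$, and the associated functions $g$ have type $0$. For all large $K$, Proposition 5.2 gives
$$\|v''-e^{-2i\phi_K}v'\|_{H^{-1}}\le CK^{-1/60}.$$
By (E3), $e^{-2i\phi_K}\to1$ as $K\to\infty$. Hence $v''=v'$. ∎

**Lemma 7.3.** *Suppose that, along a sequence $N\to\infty$, copies of $(u_N(s),u_N(t))$ on some probability space converge in probability in $H^{-1}\times H^{-1}$ to $(v,v')$. Then $v$ and $v'$ have law $\mu$, and almost surely $v'$ is a $(t-s)$-evolution of $v$.*

*Proof.* By Proposition 2.1 and Lemma 3.2, both limits have law $\mu$. Along a subsequence, almost surely, all transfer matrices over intervals with dyadic endpoints converge locally uniformly.

Let $K_N$ be the least $K_0$ such that $u_N(s)$ and $u_N(t)$ are $K$-regular for all $K\ge K_0$. By Proposition 2.1, (3.8) and Fatou's lemma, $\liminf K_N<\infty$ almost surely. Fix an outcome, and pass to a subsequence along which $K_N$ is bounded.

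Fix a dyadic $x$, and a large $K$ whose grid contains $x$. The limiting monodromy matrices are $K$-good, and $k$ and $\Psi$ converge on $\Omega_K$. By Lemma 6.1 and (4.4), the intertwiners $U_x(s,t)$ obey a bound of finite order that is uniform in $N$. Montel's theorem and a diagonal argument give limiting intertwiners for all dyadic $x$. The relations (5.1) and (4.3) pass to the limit, which gives (E1) and (E2). In case (R), the reality of $U_0(0)$ also passes to the limit.

In cases (S) and (C), the harmonic functions $G_N$ are locally uniformly bounded, by Proposition 4.1. Over any closed disc that avoids the discrete set $\{\operatorname{tr}M_0(v)=\pm2\}$, the sheets of the curves converge. So a subsequence of $G_N$ converges there, together with its derivatives.

The limit is locally bounded, and hence extends harmonically to the whole limiting curve. It has type $1$ by (4.3) and the growth bound in Proposition 4.1. The normalizations (6.1) and (6.2) pass to the limit, the second because $\chi(y)$ vanishes near the branch points. Thus $\Theta_N\to\Theta$ on $\Omega_K$. The limit of (6.5) now gives (E3). ∎

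**Convergence at a fixed time.** Take two sequences $N,N'\to\infty$, possibly with different polynomials $\mathsf m$. The laws of $(u_N(0),u_{N'}(0),u_N(t),u_{N'}(t))$ are tight in $(H^{-1})^4$, because each marginal converges to $\mu$.

In any limit law the first two coordinates agree, since both sequences of data converge to $\xi$. By Skorokhod's theorem and Lemmas 7.2 and 7.3, the last two coordinates agree as well. So $u_N(t)$ is Cauchy in probability in $H^{-1}$.

Its limit is a measurable function $\Phi_t\xi$ of $\xi$, and does not depend on $\mathsf m$. By Lemma 7.3, $\Phi_t\xi$ has law $\mu$ and is almost surely a $t$-evolution of $\xi$. Together with Lemma 7.2, this proves invariance and part 3.

**The group law.** By Lemma 7.3, $\Phi_{t+t'}\xi$ is almost surely a $t$-evolution of $\Phi_{t'}\xi$. Since $\Phi_{t'}\xi$ has law $\mu$, so is $\Phi_t\Phi_{t'}\xi$. The two agree by Lemma 7.2. This proves part 2.

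**Uniformity in time.** It suffices to treat integer $T$ and $-1<s<-1/2$. Fix $s'\in(s,-1/2)$. Let $\mathcal G_{N,K_0}$ be the event that, for all $K\ge K_0$ and all $t\in K^{-3}\mathbb Z\cap[-T,T]$,
$$u_N(t)\text{ is }K\text{-regular}\qquad\text{and}\qquad\|u_N(t)\|_{H^{s'}}\le\log K.$$
By (2.1), (3.8), Gaussian tail bounds and a union bound,
$$\lim_{K_0\to\infty}\liminf_{N\to\infty}\mathbb P(\mathcal G_{N,K_0})=1.$$

Work on this event. Let $K\ge K_0^4$, and let $t,t'$ be adjacent points of $K^{-3}\mathbb Z\cap[-T,T]$. Proposition 5.2 gives
$$\|u_N(t')-e^{-2i\phi}u_N(t)\|_{H^{-1}}\le CK^{-1/60}.$$
We also have $|e^{-2i\phi}-1|\le C(K_0)(\log K)^{-3}$. In case (R) this follows from Proposition 5.2. In the other cases it follows from (6.5) at $\kappa=K^{1/4}$ and from (6.3). The latter applies with $K_0$, because $\Theta$ is conserved and $u_N(0)$ is $K_0$-regular.

Interpolate the $H^{-1}$ bound with the $H^{s'}$ bound, and add the phase error. This gives
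$$\|u_N(t')-u_N(t)\|_{H^s}\le C(K_0)(\log K)^{-2}.$$
The right side is summable over powers of $2$. Since $u_N$ is continuous, chaining gives a modulus of continuity in $H^s$ on $\mathcal G_{N,K_0}$ that does not depend on $N$.

At each fixed time, interpolation upgrades convergence in probability from $H^{-1}$ to $H^s$. Hence $u_N$ is Cauchy in probability in $C([-T,T];H^s)$. Its limit is a continuous version of $\Phi_t\xi$. This proves part 1. ∎
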